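\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\|#1\|}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sP}{{\mathcal P}}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\diam}{diam}

\title{Borel summability of the long-range $\varepsilon$-expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}
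\begin{document}
\begin{abstract}
The critical exponents of the long-range $O(N)$ model in one, two and three dimensions are power series in $\eps$, built from Feynman integrals with non-integer edge weights. We prove that the series for $\omega$ and $1/\nu$ and the minimally subtracted renormalization group functions are Borel summable, and that their Borel transforms have no singularities outside the negative real axis.
The Borel sums of the exponents are the exponents of a non-perturbative fixed point.
\end{abstract}
\maketitle

\section{Introduction}
Multi-loop calculations in quantum field theory end with a power series which is not expected to converge. Parametric integration and graphical functions, brought together by Golz, Panzer and Schnetz \cite{GPS}, have produced the renormalization group functions of $\phi^4$ theory to six and seven loops \cite{KP,Schnetz}. Critical exponents are obtained from such results by a Borel transformation and a conformal map.

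This procedure assumes that the Borel transform is holomorphic in a plane cut along the negative real axis, and that its Laplace integral is the true exponent. For the $\eps$-expansion both assumptions are old conjectures \cite{PV,DM}. Balduf and Panzer \cite{BP} recently tested the first one to 400 loops in a tropical limit of the long-range model. They point out that no proof is known for the absence of renormalons, or of singularities off the real axis.

In this article we prove both assumptions for the long-range $O(N)$ model of Fisher, Ma and Nickel \cite{FMN}. In this model the dimension stays an integer and $\eps$ deforms the edge weights. Its series are computed and resummed in \cite{BGH,Zheng}. We do not settle the short-range model in $4-\eps$ dimensions, see Remark~\ref{scope}.

\subsection{Feynman integrals with non-integer edge weights}
We fix $d\in\{1,2,3\}$ and an integer $N\geq1$. Fields have $N$ components, and we write $\phi^2=\phi\cdot\phi$ and $\phi^4=(\phi\cdot\phi)^2$, without complex conjugation. The interaction is $\int(g_0\phi^4+\tau_0\phi^2)$ and the position space propagator is
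\[
 |x-y|^{-2\Delta},\qquad \Delta=(d-\eps)/4 .
\]
In the notation of \cite{GPS}, every edge has $\lambda\nu_e=\Delta$.

We use the standard results of analytic renormalization \cite{Speer,BGH}. Feynman integrands continue from small $\RE\Delta>0$ to distributions which are meromorphic in $\eps$. There are series $Z_g$ and $Z_\tau$ in $g$, equal to $1$ plus pure poles in $\eps$, such that $g_0=\mu^\eps gZ_g$ and $\tau_0=\mu^{d-2\Delta}\tau Z_\tau$ remove the poles at $\eps=0$ from the sum of connected graphs with external legs, to first order in $\tau$. No other counterterm occurs for $d<4$. The same counterterms work if a smooth function is added to the propagator. At fixed bare couplings,
\[
 \mu\frac{\dd g}{\dd\mu}=-\eps g+\beta(g),\qquad
 \mu\frac{\dd\tau}{\dd\mu}=-\big(d-2\Delta-\gamma(g)\big)\tau ,
\]
where the \emph{minimally subtracted} series $\beta(g)=\beta_2g^2+\ldots$ and $\gamma(g)$ do not depend on $\eps$. The equation $\beta(g_*)=\eps g_*$ defines a series $g_*=\eps/\beta_2+\ldots$, and the critical exponents are the series
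\begin{equation}\label{exponents}
 \omega(\eps)=\beta'(g_*)-\eps,\qquad 1/\nu(\eps)=d-2\Delta-\gamma(g_*).
\end{equation}
\begin{ex}
The one-loop graphs give $\beta_2=4(N+8)\operatorname{vol}(S^{d-1})>0$ and
\[
 \omega=\eps+O(\eps^2),\qquad \frac1\nu=\frac{d+\eps}2-\frac{N+2}{N+8}\,\eps+O(\eps^2).
\]
\end{ex}
To separate scales, choose a radial function $\chi\geq0$, $\chi\neq0$, supported in $|x|\leq\frac14$, with $|\partial^\alpha\chi|\leq C^{|\alpha|+1}|\alpha|!^2$. Let $v$ have the Fourier transform $\exp(-|p|^{1/2})$, and put $u=(\chi*\chi)v$. The derivatives of $v$ obey the same kind of bound as those of $\chi$. The Fourier transform of $u$ is at least $c\exp(-|p|^{1/2})$, because $|p|^{1/2}$ is subadditive.

The integral $\int_0^\infty l^{-2\Delta}u(x/l)\,\dd l/l$ equals $|x|^{-2\Delta}$ up to a factor which is holomorphic and positive at $\eps=0$. We absorb this factor into the field. For $L>1$ let
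\[
 \Gamma(x)=\int_1^Ll^{-2\Delta}u(x/l)\frac{\dd l}{l}.
\]
It vanishes for $|x|\geq L/2$. Let $\zeta$ be a centered Gau{\ss}ian field whose components are independent with covariance $\hbar\Gamma$. Wilson's transformation $V\mapsto V^{\rm new}$ is
\begin{equation}\label{wilson}
 \exp\big(-V^{\rm new}(\psi)\big)=\mathrm{const}\cdot\EE\exp\big(-V(L^{-\Delta}\psi(\cdot/L)+\zeta)\big).
\end{equation}

Let $-V(g,\tau)$ be the sum of connected amputated graphs with at least one leg, computed with $\mu=1$ and the propagator $\int_0^1l^{-2\Delta}u(x/l)\,\dd l/l$. For $\hbar=1$, the transformation \eqref{wilson} replaces $g$ and $\tau$ in $V(g,\tau)$ by their values at $\mu=1/L$. Hence $V^*=V(g_*,0)$ is a formal fixed point for every $L>1$. The derivatives $\partial_\tau V$ and $\partial_gV$ at $(g_*,0)$ are formal eigenvectors, with eigenvalues $L^{1/\nu}$ and $L^{-\omega}$.

\subsection{Borel transforms}
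The Borel transform of a series $f=\sum f_nx^n$ is $\hat f(t)=\sum f_nt^n/n!$. Its Borel sum is $\int_0^\infty\ee^{-s}\hat f(xs)\,\dd s$.
\begin{thm}\label{mainthm}
Let $d\in\{1,2,3\}$ and $N\geq1$. Let $f$ be one of the series $\omega(\eps)$, $1/\nu(\eps)$, $\beta(g)$, $\gamma(g)$. Then there is an $r>0$ such that
\begin{enumerate}
\item[(B1)] $\hat f(t)$ converges for $|t|<r$,
\item[(B2)] $\hat f$ extends holomorphically to $\CC\setminus(-\infty,-r]$, and
\item[(B3)] $|\hat f(t)|\leq C_\delta\,\ee^{C_\delta|t|}$ on every sector $|\arg t|\leq\pi-\delta$.
\end{enumerate}
In particular, $f$ is Borel summable.
\end{thm}
So there are no singularities on the positive axis, where ultraviolet renormalons would lie, and none off the real axis. Corollary~\ref{sumcor} identifies the sums.

Borel summability in the coupling constant is classical for $\phi^4$ theory in two and three dimensions \cite{EMS,MS} and for the infrared theory in four dimensions \cite{FMRS}. These are expansions around Gau{\ss}ian fixed points. Non-Gau{\ss}ian long-range fixed points were constructed by Brydges, Dimock and Hurd \cite{BDH} and by Brydges, Mitter and Scoppola \cite{BMS}, see also \cite{Abdesselam}. Slade \cite{Slade} determined exponents of the lattice model to first order in $\eps$. For Dyson's hierarchical model, Collet and Eckmann \cite{CE} showed that the $\eps$-expansion is asymptotic. For a fermionic long-range model, which has no large field problem, Giuliani, Mastropietro and Rychkov \cite{GMR} showed that it converges.

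We obtain Theorem~\ref{mainthm} by constructing the bosonic fixed point for complex $\eps$, on sectors whose opening approaches $3\pi$.

\subsection{Polymer activities}
We describe $\exp(-V)$ in the polymer coordinates of \cite{BY,BDH,BMS,Brydges}. A \emph{block} is a closed unit cube with integer corners. A \emph{polymer} $X$ is a connected, non-empty, finite union of blocks, and $|X|$ is the number of its blocks. We call $X$ \emph{small} if $|X|\leq2^d$. The union of the blocks which meet $X$ is $X^+$. From now on $L$ is a large integer, and $\overline X$ is the smallest union of blocks with $X\subseteq L\overline X$.

For a smooth $\CC^N$-valued field we put $\norm{\phi}_X^2=p_X(\phi)+q_X(\phi)$, where
\[
 p_X(\phi)=\int_X|\phi|^2,\qquad
 q_X(\phi)=\sum_{\alpha\neq0}\big(M^{|\alpha|}|\alpha|!^2\big)^{-2}\int_X|\partial^\alpha\phi|^2 .
\]
The constant $M$ depends only on $d$ and $\chi$. It is chosen in Lemma~\ref{modes}.
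\begin{defn}
For $s=1,2$, let $T_s(X)$ be the set of fields on $X^+$ of finite norm with $\norm{\IM\phi}_B<s$ for all blocks $B\subseteq X^+$. An \emph{activity} $K$ assigns to each polymer an $O(N)$-invariant holomorphic function $K(X,\cdot)$ on $T_s(X)$, compatibly with integer translations. Given $A>1$, let $E_s$ be the Banach space of activities with finite norm
\[
 \norm{K}_s=\sup_{X}\sup_{\phi\in T_s(X)}\frac{A^{|X|}|K(X,\phi)|}{G_s(X,\phi)},\qquad
 G_s(X,\phi)=\exp\Big(-s\,p_X(\phi)+\frac{q_{X^+}(\phi)}s\Big).
\]
\end{defn}
Note that $E_2\subset E_1$. For $\RE a>0$ we put $I(X,\phi)=\exp(-a\int_X\phi^4)$. On a torus $\Lambda$, an activity represents the Boltzmann factor\footnote{Polymers which wrap around the torus need activities of their own. These do not influence the other activities and play no role below.}
\[
 Z_K(\phi)=\sum_{\{X_i\}\text{ pairwise disjoint}}I\Big(\Lambda\setminus\bigcup_iX_i,\phi\Big)\prod_iK(X_i,\phi).
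\]

For small $X$, consider the Taylor expansion of $K(X,\phi)/I(X,\phi)$ at $\phi=0$. By $O(N)$-invariance there is a unique functional
\[
 \ell(X,\phi)=c_0(X)+\int_X\big(c_2(X)\phi^2+\mathbf c(X)\cdot\nabla\phi^2\big)
\]
which agrees with the terms of degree $\leq2$ on affine fields, to first order in their slope. We define $c_4(X)$ such that $c_4(X)\int_X\phi^4$ agrees with the quartic term on constant fields. Let $\lambda_j(K)$ be the sum of $c_j(X)$ over the small polymers containing a given block.

From now on, $\phi$ and $\tilde\phi$ are related to $\psi$ by
\[
 \phi=L^{-d/4}\psi(\cdot/L),\qquad\tilde\phi=L^{\eps/4}\phi+\zeta .
\]
For small polymers $Y$ we put
\[
 J(Y,\psi)=\delta_{|Y|,1}\,\lambda_2(K)\int_{LY}\phi^2-\sum_{X\text{ small},\ \overline X=Y}\ell(X,\phi).
\]
On a torus, the sum of $J(Y,\psi)$ over all $Y$ does not depend on $\psi$.
\begin{defn}
For $\hbar>0$ and real $\eps$, the \emph{renormalization group map} is
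\begin{multline}\label{Rdef}
 R(K)(U,\psi)=\sum I\Big(LU\setminus\big(\textstyle\bigcup_i X_i\cup\bigcup_j B_j\big),\phi\Big)
 \displaystyle\prod_k\big(\ee^{J(Y_k,\psi)}-1\big)\\
 \times\EE\Big[\prod_iK(X_i,\tilde\phi)\prod_j\big(I(B_j,\tilde\phi)-I(B_j,\phi)\big)\Big].
\end{multline}
The sum runs over sets of pairwise disjoint polymers $X_i$, sets of blocks $B_j$ contained in no $X_i$, and sets of small polymers $Y_k$, such that the union of all $\overline X_i$, $\overline B_j$, $Y_k$ is the polymer $U$.
\end{defn}
This map expresses \eqref{wilson}, in the sense that
\begin{equation}\label{exact}
 Z_{R(K)}(\psi)=\mathrm{const}\cdot\EE Z_K(\tilde\phi).
\end{equation}
Indeed, multiply $\EE Z_K(\tilde\phi)$ by the constant $\prod_Y\ee^{J(Y,\psi)}$. Expand each $\ee^J$ around $1$ and each $I(B,\tilde\phi)$ around $I(B,\phi)$. Group the factors by the connected components of the union of the $\overline X_i$, $\overline B_j$, $Y_k$. The expectation factorizes over these components because $\Gamma$ has range $L/2$. Every remaining block $B$ contributes $I(LB,\phi)=I(B,\psi)$.

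For complex $\hbar$ and $\eps$ there is no Gau{\ss}ian probability measure. Moreover, multiplication by $L^{\eps/4}$ moves large fields out of the domain of $K$. Nevertheless, $R$ can be continued.
\begin{thm}\label{contthm}
Fix $\vartheta\in(\pi/3,\pi/2)$. Let $L$, and then $A$, be large enough. Then there are $\hbar_0,r_0>0$ such that $R$ extends to a holomorphic $E_2$-valued function of $(a,\hbar,\eps,K)$ on the domain
\begin{equation}\label{domain}
 \tfrac12<|a|<2,\quad|\arg a|<\vartheta,\quad|\arg\hbar|<\vartheta,\quad|\eps|^{3/2}<|\hbar|<\hbar_0,\quad\norm{K}_1<r_0 .
\end{equation}
On this domain, $\norm{\partial_\hbar^i\partial_\eps^jR}_2\leq C^{i+j+1}(i+j)!^2$ for some constant $C$.
\end{thm}

\subsection{The fixed point}
A holomorphic function $f$ on a sector has a \emph{Gevrey expansion} $\sum f_nh^n$ if every closed subsector has a constant $C$ such that, near $h=0$ and for all $n$,
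\[
 \Big\|f(h)-\sum_{k<n}f_kh^k\Big\|\leq C^{n+1}n!\,|h|^n .
\]
We normalize the quartic coupling to $a$ and treat $\eps$ as an unknown. This makes the fixed point equation non-degenerate at $\hbar=0$.
\begin{thm}\label{fixthm}
Fix $\vartheta\in(\pi/3,\pi/2)$, and let $L$ and then $A$ be large enough. For $a$ and small $\hbar$ as in \eqref{domain}, there are holomorphic functions $\eps(a,\hbar)$ and $K(a,\hbar)$ of size $O(\hbar)$ with $R(K)=K$ and $\lambda_4(K)=0$. The spectrum of $\partial_KR$ at this point consists of a simple eigenvalue $\Lambda_2$ near $L^{d/2}$, a simple eigenvalue $\Lambda_4$ near $1$, and a subset of the disc $|z|\leq2/3$.

The numbers $\eps$, $\Lambda_2$, $\Lambda_4$ depend only on $h=\sqrt a\,\hbar$, and they have Gevrey expansions in the sector $|\arg h|<3\vartheta/2$. These expansions satisfy
\[
 \eps=b_0h^2+O(h^3)\quad\text{with }b_0>0,\qquad\Lambda_2=L^{1/\nu(\eps)},\qquad\Lambda_4=L^{-\omega(\eps)}.
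\]
\end{thm}
For $a=1$ and $\hbar>0$ the fixed point is real, and $\eps$ takes all small positive values.
\begin{cor}\label{sumcor}
For small $\eps>0$, the Borel sums of $1/\nu$ and $\omega$ are the exact exponents $\log_L\Lambda_2$ and $-\log_L\Lambda_4$. In particular, the exact exponents depend neither on $L$ nor on $\chi$.
\end{cor}
\begin{remark}\label{scope}
The proof uses fields on $\RR^d$, so it does not apply in non-integer dimensions. Borel summability of the short-range expansion around $d=4$ is not proved here. We also do not determine the optimal $r$ in Theorem~\ref{mainthm}.
\end{remark}

\section{proof of Theorem~\ref{contthm}}
Constants $C,c,\kappa>0$ depend only on $d$, $N$, $\chi$ and $\vartheta$. Constants $C_L,c_L>0$ may also depend on $L$, but not on $A$. In this section $U$ is a polymer, $W=(LU)^+$ and $\psi\in T_2(U)$. We abbreviate $\norm{\psi}=\norm{\psi}_{U^+}$.
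\begin{lem}\label{scaling}
The following holds for large $L$.
\begin{enumerate}
\item[(a)] $\norm{\phi}_B\leq CL^{-d/4}\norm{\psi}_{\overline B}$ and $\norm{\IM\phi}_B\leq1/4$ for all blocks $B\subseteq W$.
\item[(b)] For every union of blocks $X\subseteq LU$,
\[
 |I(LU\setminus X,\phi)|\exp\big(-\tfrac12p_X(\phi)+3^{d+1}q_W(\phi)\big)\leq C^{|U|}G_2(U,\psi)\,\ee^{-2\kappa\norm{\psi}^2}.
\]
\item[(c)] A polymer $X$ which is not small has $|X|\geq(1+c)|\overline X|$.
\end{enumerate}
\end{lem}
\begin{proof}
Sobolev's inequality gives
\begin{equation}\label{sobolev}
 \sup_B|\partial^\alpha\phi|\leq CL^{-d/4-|\alpha|}M^{|\alpha|}(|\alpha|+2)!^2\,\norm{\psi}_{\overline B}.
\end{equation}
Applied to $\psi$ and to $\IM\psi$, this proves (a).

The imaginary part of $\psi$ is pointwise bounded. Therefore
\begin{equation}\label{stable}
 \RE(a\psi^4)\geq c|\psi|^4-C\geq3|\psi|^2-C'.
\end{equation}
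Moreover $p_X(\phi)=L^{d/2}p_{X/L}(\psi)$ and $q_W(\phi)\leq L^{d/2-2}q_{U^+}(\psi)$. Since $d<4$, the left-hand side of (b) is at most $C^{|U|}\exp(-3p_U(\psi)+q_{U^+}(\psi)/4)$. Poincar\'e's inequality on the cubes $B^+$, $B\subseteq U$, gives $2\kappa\norm{\psi}^2\leq p_U(\psi)+q_{U^+}(\psi)/4$ for some $\kappa>0$. This proves (b).

Part (c) is standard \cite{Brydges}. A polymer which is not small contains at least $c|X|$ polymers of $2^d+1$ blocks which have no block in common. Each of them is covered by $2^d$ cubes of the form $LB$, so two of its blocks lie in the same cube.
\end{proof}

Next we write $\zeta$ as a sum of independent local modes with real profiles. The same modes can represent $\phi$, because dilation improves the regularity of our fields.
\begin{lem}\label{modes}
There are real fields $e_k$, with supports of diameter at most $C_L$, such that the covariance of $\zeta$ is $\hbar\sum_k\sigma_k(\eps)\,e_k\otimes e_k$. Each $\sigma_k$ is either $1$ or $1+(\eps/2\delta)^n$ with $n\geq1$, where $L^\delta=2$. The norms $m_k=\norm{e_k}_{\RR^d}$ satisfy
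\begin{equation}\label{summable}
 \sum_{k\colon\operatorname{supp}e_k\cap B\neq\emptyset}m_k^{1/2}\leq C_L\quad\text{for all blocks }B.
\end{equation}
For large $L$ there are numbers $y_k$, linear in $\psi$ and real for real $\psi$, with $\phi=\sum y_ke_k$ on $W$ and $\sum|y_k|^2\leq C_L\norm{\psi}^2$.
\end{lem}
\begin{proof}
It suffices to treat one component. Put $\rho_0(l)=2-l^\delta$ and $\rho_n(l)=(\delta\log l)^n/n!$ for $n\geq1$. On $[1,L]$ we have $0\leq\rho_n\leq1/n!$ and
\[
 l^{\eps/2}=\rho_0(l)+\sum_{n\geq1}\big(1+(\eps/2\delta)^n\big)\rho_n(l).
\]
Thus $\Gamma(x-x')$ is a sum over $n$ and blocks $B$, with these coefficients, of the kernels
\[
 \Gamma_{n,B}(x,x')=\int_1^L\frac{\dd l}l\,l^{-3d/2}\rho_n(l)\,v\Big(\frac{x-x'}l\Big)\int_B\chi\Big(\frac{x-z}l\Big)\chi\Big(\frac{x'-z}l\Big)\dd z .
\]
They are real, positive semidefinite and supported within distance $L$ of $B$. Their derivatives $\partial_x^\alpha\partial_{x'}^\alpha$ are bounded by $C_LM_0^{2|\alpha|}|\alpha|!^4/n!$, where $M_0$ depends only on $d$ and $\chi$.

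We choose $M=4M_0$. Then $\Gamma_{n,B}$ has trace at most $C_L/n!$ in the Hilbert space of fields normed with $M/2$ in place of $M$. On fields supported in a fixed cube, the embedding of this space into the one normed with $M$ has rapidly decreasing singular values, as one sees from Fourier series. Hence the $j$th eigenvalue of $\Gamma_{n,B}$ in the latter space is at most $C_Lj^{-8}/n!$. The spectral decompositions of all $\Gamma_{n,B}$ provide the $e_k$, with eigenvalues $m_k^2$. This gives \eqref{summable}.

Let $\chi_U$ be the convolution of $\chi/\int\chi$ with the indicator function of the $\frac12$-neighborhood of $U$. The $L^2$-norm of $\partial^\alpha(\chi_U\psi)$ is at most $C^{|\alpha|+1}|\alpha|!^2\norm{\psi}$. The field $f=L^{-d/4}(\chi_U\psi)(\cdot/L)$ equals $\phi$ on $W$, and its Fourier transform $\tilde f$ therefore satisfies
\[
 \int|\tilde f(p)|^2\exp\big(c\sqrt L\,|p|^{1/2}\big)\dd p\leq C_L\norm{\psi}^2 .
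\]
The Fourier transform of $\Gamma_0=\Gamma|_{\eps=0}=\sum e_k\otimes e_k$ is at least $c\exp(-2|p|^{1/2})$. For large $L$ we may thus put $y_k=\int e_k\,\Gamma_0^{-1}f$. Then $\sum y_ke_k=f$ and $\sum|y_k|^2=\int\bar f\,\Gamma_0^{-1}f\leq C_L\norm{\psi}^2$.
\end{proof}

\begin{lem}\label{gauss}
Let $b\geq4$. Let $F(\tilde\phi,\psi)$ be holomorphic and depend on $\tilde\phi$ only on $W$. Assume that, with a locally bounded function $Q$,
\[
 |F(\phi+\xi,\psi)|\leq Q(\psi)\,\ee^{b\norm{\xi}_W^2}\quad\text{whenever $\norm{\IM\xi}_B\leq\tfrac12$ for all }B\subseteq W.
\]
If $\hbar_0=\hbar_0(L,b)$ is small, then $\EE F(\tilde\phi,\psi)$ extends holomorphically to the values of $(\hbar,\eps)$ in \eqref{domain}, and
\[
 |\partial_\hbar^i\partial_\eps^j\,\EE F|\leq C_L^{|U|}(C_Lb)^{i+j}(i+j)!^2\,Q(\psi)\,\ee^{\kappa\norm{\psi}^2}.
\]
The constant $C_L$ does not depend on $b$.
\end{lem}
\begin{proof}
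We keep only modes whose support meets $W$, and at first only finitely many of them. By \eqref{summable} and the Cauchy--Schwarz inequality,
\begin{equation}\label{modebound}
 \sum_km_k\leq C_L|U|,\qquad\Big\|\sum_kz_ke_k\Big\|_W^2\leq C_L\sum_km_k|z_k|^2 .
\end{equation}
Put $s_k=\hbar\sigma_k(\eps)$ and $\eta_k=(L^{\eps/4}-1)y_k$. For small $\hbar_0$, all $|s_k|$ are comparable to $|\hbar|$, and $|\arg s_k|\leq\vartheta'$ for a fixed $\vartheta'<\pi/2$. We move the factor $L^{\eps/4}$ into the Gau{\ss}ian weight by a Cameron--Martin shift and define
\[
 \Phi[F]=\int_{z_k\in\RR}F\Big(\phi+\sum_kz_ke_k,\psi\Big)\prod_k\ee^{-(z_k-\eta_k)^2/2s_k}\frac{\dd z_k}{\sqrt{2\pi s_k}} .
\]
This is holomorphic in $(\hbar,\eps,\psi)$.

Taking absolute values here would cost a constant factor for every mode, so we first deform the contours. Put $t_k=c_Lm_k^{-1/2}$, with $c_L$ so small that $|z_k|\leq t_k$ for all $k$ implies $\norm{\sum z_ke_k}_B\leq1/4$ for all $B$. We let $z_k$ follow the line $\sqrt{s_k}\,\RR$ while $|\IM z_k|\leq t_k$, and then continue horizontally at both ends.

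On the central part we substitute $z_k=\sqrt{s_k}\,x$ with real $x$. The absolute value of the weight is then a shifted standard Gau{\ss}ian density in $x$, times at most $\exp(|\eta_k|^2/2|s_k|)$. On the horizontal parts we have $|z_k|\geq t_k$ and $\RE(z_k^2/s_k)\geq|z_k|^2\cos\vartheta'/|s_k|$. These parts contribute at most $C\exp(-ct_k^2/|\hbar|+C|\eta_k|^2/|\hbar|)$ to the next integral. Because $\exp(-ct_k^2/|\hbar|)\leq C_Lm_k|\hbar|$, we obtain for small $b|\hbar|$
\[
 \int\ee^{2C_Lbm_k|z_k|^2}\bigg|\ee^{-(z_k-\eta_k)^2/2s_k}\frac{\dd z_k}{\sqrt{2\pi s_k}}\bigg|
 \leq\big(1+C_L'bm_k|\hbar|\big)\,\ee^{C|\eta_k|^2/|\hbar|}.
\]
Let $H$ be holomorphic, with $|H(\phi+\xi)|\leq\exp(2b\norm{\xi}_W^2)$ whenever all $\norm{\IM\xi}_B\leq1/4$. We multiply the last estimate over $k$ and use \eqref{modebound}. Since $|\eps|^2<|\hbar|^{4/3}$, this gives
\begin{equation}\label{basic}
 |\Phi[H]|\leq\exp\Big(C_Lb|\hbar||U|+C_L\frac{|\eps|^2}{|\hbar|}\norm{\psi}^2\Big)\leq\exp\big(|U|+\tfrac\kappa2\norm{\psi}^2\big).
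\end{equation}

We turn to derivatives. Let $\phi'=\sum y_ke_k$, summed over the retained modes, so that $\norm{\phi'}_W\leq C_L\norm{\psi}$. If $s_k$ changes by $\delta s_k$ and $\eta_k$ by $wy_k$, then integration by parts shows that the formal Taylor series of $\Phi[F]$ is
\[
 \Phi\Big[\exp\Big(w\,\partial_{\phi'}+\frac12\sum_k\delta s_k\,\partial_{e_k}^2\Big)F\Big].
\]
We apply Cauchy's estimate with radius $t_k/\sqrt b$ in the direction $e_k$ and radius $1/(4C_L\sqrt b\norm{\psi})$ in the direction $\phi'$. This moves the field by at most $1/(2\sqrt b)$ on each block, which costs a factor $C_L^{|U|}$. By \eqref{basic} and $(2n)!\leq4^nn!^2$, the Taylor series is majorized by
\[
 C_L^{|U|}Q(\psi)\,\ee^{\kappa\norm{\psi}^2/2}\ \sum_{n\geq0}\big(C_L\sqrt b\norm{\psi}w\big)^n\ \prod_k\sum_{n\geq0}n!\,\big(2bt_k^{-2}\delta s_k\big)^n .
\]
As series in the increments of $\hbar$ and $\eps$, all $\delta s_k$ and $w$ have a common convergent majorant $x$ without constant term, which depends only on $L$. The coefficient of $x^n$ in the product over $k$ is at most $n!(2b)^n$ times the complete symmetric polynomial of degree $n$ in the $t_k^{-2}$. This polynomial is at most $\rho^{-n}\prod_k(1-\rho t_k^{-2})^{-1}\leq C_L^{n+|U|}$, for a small $\rho$ depending on $L$. Together with $\norm{\psi}^n\leq n!\,\ee^{\norm{\psi}}\leq Cn!\,\ee^{\kappa\norm{\psi}^2/2}$, this proves the asserted bound for $\Phi[F]$, uniformly in the number of modes.

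Finally let the number of modes tend to infinity. For real $\hbar$, $\eps$ and $\psi$, the integrals $\Phi[F]$ converge to $\EE F(\tilde\phi,\psi)$, because the mode expansions converge in $\norm{\cdot}_W$ and the integrands are uniformly integrable. Vitali's theorem gives convergence on the whole complex domain. The bounds pass to the limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{contthm}]
Consider one term of \eqref{Rdef}, and let $\tilde\phi=\phi+\xi$ with all $\norm{\IM\xi}_B\leq1/2$. By Lemma~\ref{scaling}(a), the field $\tilde\phi$ lies in every $T_1(X_i)$. We use
\[
 p(\phi+\xi)\geq\tfrac12p(\phi)-p(\xi),\qquad q(\phi+\xi)\leq2q(\phi)+2q(\xi).
\]
Differentiating along the segment from $\phi$ to $\tilde\phi$, where \eqref{stable} holds as well, we get
\[
 |I(B,\tilde\phi)-I(B,\phi)|\leq C\norm{\xi}_B\,\ee^{-p_B(\phi)/2+p_B(\xi)} .
\]
We also have $\norm{\xi}_B\leq b^{-1/2}\exp(b\norm{\xi}_B^2/2)$, and every block lies in at most $3^d$ of the sets $X_i^+$. Let $F$ be the product of all factors of the term except those containing $J$. For large $b$, Lemma~\ref{scaling}(b) shows that $F$ satisfies the assumption of Lemma~\ref{gauss} with
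\[
 Q(\psi)=C^{|U|}G_2(U,\psi)\,\ee^{-2\kappa\norm{\psi}^2}\prod_i\big(r_0A^{-|X_i|}\big)\prod_j\big(Cb^{-1/2}\big).
\]
Cauchy's estimate bounds the coefficients of $\ell(X,\cdot)$ by $C\norm{K}_1A^{-|X|}$. Hence $|J(Y,\psi)|\leq C_Lr_0(1+\norm{\psi}_Y^2)$. Every block lies in at most $C$ small polymers, so for small $r_0$
\[
 \prod_k\big|\ee^{J(Y_k,\psi)}-1\big|\leq C^{|U|}\ee^{\kappa\norm{\psi}^2}\prod_k\big(C_Lr_0^{1/2}\big).
\]
The sum \eqref{Rdef} has at most $C_L^{|U|}$ terms. Thus there is a constant $D_L\geq1$, independent of $A$, $b$ and $r_0$, such that every derivative of order $n$ in $(\hbar,\eps)$ of $R(K)(U,\psi)$ is bounded by
\[
 (C_Lb)^nn!^2\,G_2(U,\psi)\,D_L^{|U|}\max\ \prod_i\big(r_0A^{-|X_i|}\big)\prod_j\big(Cb^{-1/2}\big)\prod_k\big(C_Lr_0^{1/2}\big).
\]

By Lemma~\ref{scaling}(c) we can choose $A$ so large that $A^{-|X|}\leq(D_LA)^{-|\overline X|}$ whenever $X$ is not small. Then we choose $b$ so large and $r_0\leq1$ so small that each of the other factors is at most $(D_LA)^{-2^d}$. Finally we take $\hbar_0$ from Lemma~\ref{gauss}. Because the $\overline X_i$, $\overline B_j$, $Y_k$ cover $U$, the maximum is at most $(D_LA)^{-|U|}$. This is the required bound in $E_2$.

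Each value $R(K)(U,\psi)$ is holomorphic in all parameters. As $R$ is bounded, it is holomorphic with values in $E_2$.
\end{proof}

\section{proof of Theorem~\ref{fixthm}}
We need the following classical results, see \cite{Balser}.
\begin{thm}\label{asymptotics}
Let $f$ be holomorphic on a sector, with values in a Banach space.
\begin{enumerate}
\item[(a)] The function $f$ has a Gevrey expansion if and only if $\norm{f^{(n)}}\leq C^{n+1}n!^2$ near $0$ on every closed subsector.
\item[(b)] (Ramis--Sibuya) This holds if and only if, on every sufficiently narrow closed subsector, $f$ belongs to a finite family of bounded holomorphic functions on sectors covering a punctured disc, with differences $O(\ee^{-c/|h|})$ on the overlaps.
\item[(c)] (Watson) A series is the Gevrey expansion of a function on $|\arg h|<\pi/2+\delta$ if and only if its Borel transform converges near $0$ and continues to $|\arg t|<\delta$, with at most exponential growth on closed subsectors. The function is then the Borel sum.
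\end{enumerate}
\end{thm}
By (b), Gevrey expansions are inherited by products, by compositions with and inverses of functions $h+O(h^2)$, and by solutions obtained from the implicit function theorem: one performs the operation on each sector of the covering. They are also preserved by integration and, if $f_0=0$, by division by $h$.

At $\hbar=\eps=0$ and $K=0$, the map $R$ vanishes. Its derivative with respect to $K$ is
\[
 \sL K(U,\psi)=\sum_{\overline X=U}K(X,\phi)I(LU\setminus X,\phi)+J(U,\psi)I(U,\psi),
\]
where $J(U,\psi)=0$ unless $U$ is small. For $j=2,4$ let
\[
 k_j(X,\psi)=\delta_{|X|,1}\,I(X,\psi)\int_X\psi^j .
\]
Then $\sL k_2=L^{d/2}k_2$ and $\sL k_4=k_4$. The derivative of $R$ with respect to $\eps$ at the same point is $-a(\log L)k_4$.
\begin{lem}\label{contraction}
If $L$ and then $A$ are large enough, then
\[
 \norm{\sL K-L^{d/2}\lambda_2(K)k_2-\lambda_4(K)k_4}_1\leq\tfrac12\norm{K}_1 .
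\]
\end{lem}
\begin{proof}
Let $\norm{K}_1=1$. For small $X$ put
\[
 K'(X,\phi)=K(X,\phi)-I(X,\phi)\Big(\ell(X,\phi)+c_4(X)\int_X\phi^4\Big).
\]
At $(U,\psi)$, the activity to be estimated equals
\begin{multline}\label{three}
 \sum_{X\text{ not small}}K(X,\phi)I(LU\setminus X,\phi)+\sum_{X\text{ small}}K'(X,\phi)I(LU\setminus X,\phi)\\
 +I(U,\psi)\Big(\sum_{X\text{ small}}c_4(X)\int_X\phi^4-\delta_{|U|,1}\lambda_4(K)\int_{LU}\phi^4\Big),
\end{multline}
where all sums are restricted to $\overline X=U$.

Let $X$ be small, and let $P_0+P_2+P_4$ be the Taylor polynomial of degree four of $K(X,\cdot)/I(X,\cdot)$. By Cauchy's estimate, each $P_j$ has norm at most $CA^{-|X|}$. We also have $|I(X,\phi)|\leq CG_1(X,\phi)$. It follows that
\[
 |K-I\,(P_0+P_2+P_4)|(X,\phi)\leq CA^{-|X|}\norm{\phi}_{X^+}^6G_1(X,\phi),
\]
by the Schwarz lemma if $\norm{\phi}_{X^+}\leq1/2$, and term by term otherwise.

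On $X^+$ we split $\phi$ into its value at a point, its linear Taylor term and a remainder. By \eqref{sobolev}, these have norms at most $CL^{-d/4-i}\norm{\psi}$, with $i=0,1,2$. By the definitions of $\ell$ and $c_4$,
\begin{align*}
 |P_0+P_2(\phi)-\ell(X,\phi)|&\leq CA^{-|X|}L^{-d/2-2}\norm{\psi}^2,\\
 \Big|P_4(\phi)-c_4(X)\int_X\phi^4\Big|&\leq CA^{-|X|}L^{-d-1}\norm{\psi}^4 .
\end{align*}
For $1\leq d\leq3$, the exponents $3d/2$, $d/2+2$ and $d+1$ are all at least $d+1/2$. Hence
\[
 |K'(X,\phi)|\leq CA^{-|X|}L^{-d-1/2}(1+\norm{\psi})^6G_1(X,\phi).
\]
There are at most $CL^d$ small polymers with $\overline X=U$, and they have $|U|\leq|X|\leq2^d$. By Lemma~\ref{scaling}(b), the second sum in \eqref{three} has norm at most $CL^{-1/2}$.

In the last line of \eqref{three}, only blocks within distance $2^d$ of the boundary of a cube $LB$ contribute. There are at most $CL^{d-1}$ of them, and each gives at most $CA^{-|U|}L^{-d}\norm{\psi}^4|I(U,\psi)|$. So this line has norm at most $C/L$.

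We fix $L$ such that these two contributions add up to at most $1/4$. By Lemma~\ref{scaling}(b) and (c), the first sum has norm at most $\sup_U(C2^{L^d}A^{-c})^{|U|}$. For large $A$ this is at most $1/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fixthm}]
\emph{Existence.} By Lemma~\ref{contraction}, the operator $\sL$ has norm at most $1/2$ on $E_1/\langle k_2,k_4\rangle$. So its spectrum consists of the simple eigenvalues $L^{d/2}$ and $1$ and a subset of $|z|\leq1/2$.

Put $\eps=\hbar e$ and $K=\hbar k$, with $(e,k)$ in an arbitrary fixed ball. By Theorems~\ref{contthm} and \ref{asymptotics}(a), the function $R(K)/\hbar$ has a Gevrey expansion in $\hbar$, with values in the bounded holomorphic functions of $(a,e,k)$. Its constant term is $\sL k-ea(\log L)k_4+k_*$ for some $k_*=k_*(a)$. Because $\lambda_4(k_4)=1$, the linear map
\[
 \CC\times\ker\lambda_4\longrightarrow E_1,\qquad(e,k)\longmapsto(1-\sL)k+ea(\log L)k_4
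\]
is an isomorphism, with inverse bounded uniformly in $a$. So in every sufficiently large ball, the equations $R(K)=K$ and $\lambda_4(K)=0$ have a unique solution for small $\hbar$. It is holomorphic and has a Gevrey expansion. By uniqueness it is real for real $a$ and $\hbar$.

At this solution $\partial_KR=\sL+O(\hbar)$, which gives the statement on the spectrum. A second application of the implicit function theorem gives Gevrey expansions for $\Lambda_2$, $\Lambda_4$ and their eigenvectors.

\emph{Dependence on $h$.} For real $s$ near $1$, the substitution $K(X,\phi)\mapsto K(X,s\phi)$ maps $E_2$ boundedly into $E_1$. It intertwines the maps $R$ with parameters $(a,\hbar)$ and $(as^4,\hbar s^{-2})$. For real $\hbar$ and $\eps$ this is clear from \eqref{Rdef}, and it persists under continuation. The condition $\lambda_4(K)=0$ is preserved.

Since $R$ takes values in $E_2$, the fixed point is $O(\hbar)$ in $E_2$, and the two eigenvectors lie in $E_2$. By uniqueness, $\eps$, $\Lambda_2$ and $\Lambda_4$ are invariant under $(a,\hbar)\mapsto(as^4,\hbar s^{-2})$. Hence they are annihilated by $2a\partial_a-\hbar\partial_\hbar$. For small $h$, the pairs $(a,\hbar)$ in our domain with $\sqrt a\,\hbar=h$ form a connected set. So we obtain functions of $h$ on $|\arg h|<3\vartheta/2$, with Gevrey expansions.

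\emph{The formal fixed point.} Call an activity \emph{finite} if, for some $m$, it vanishes for $|X|>m$ and each $K(X,\cdot)/I(X,\cdot)$ is a polynomial of degree at most $m$. For fixed $m\geq4$, these activities form a closed $\sL$-invariant subspace which contains $k_2$ and $k_4$. The asymptotic expansion of \eqref{Rdef} is given by formal Gau{\ss}ian integration, and each order involves only boundedly many $X_i$, $B_j$, $Y_k$. Modulo $k_2$ and $k_4$, the equations at each order are solved by a Neumann series in $\sL$. By induction, all coefficients in the expansions of the fixed point and of its two eigenvectors are finite.

Let $\sP$ be the space of functionals $P(\psi)=\sum_{n\in\ZZ^d}P^0(\psi(\cdot+n))$ on compactly supported fields of finite norm. Here $P^0$ is an $O(N)$-invariant polynomial without constant term, continuous for some $\norm{\cdot}_X$. Put
\[
 S_lP(\psi)=P\big(l^{-d/4}\psi(\cdot/l)\big).
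\]
The Taylor estimates in the proof of Lemma~\ref{contraction}, with $l$ in place of $L$, give a unique decomposition
\begin{equation}\label{decomp}
 P=[P]_2\int\psi^2+[P]_4\int\psi^4+P^{\rm irr},\qquad\lim_{l\to\infty}S_lP^{\rm irr}(\psi)=0 .
\end{equation}
We expand $V=-\log Z_K$ formally in $\hbar$ and drop the field-independent part. Each order is a sum over clusters of bounded size. So it does not depend on the torus once this is large, and it defines an element of $\sP$. By \eqref{exact}, the series $V=a\int\psi^4+O(\hbar)$ is a formal fixed point of \eqref{wilson}. Differentiating \eqref{exact} with respect to $K$ gives formal eigenvectors $\int\psi^j+O(\hbar)$ with eigenvalues $\Lambda_j$, for $j=2,4$.

\emph{Comparison with minimal subtraction.} The coefficients of $V^*$ lie in $\sP$, because their kernels are distributions with compact support modulo translations. The part of degree $2k$ is $O(\eps^{\max(1,k-1)})$, and $[V^*]_4=\eps/b_0+O(\eps^2)$ with $b_0>0$. So there is a unique series $\tilde\eps=b_0a\hbar^2+O(\hbar^3)$ such that
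\[
 \tilde V(\psi)=V^*(\hbar^{-1/2}\psi)\big|_{\eps=\tilde\eps}
\]
has $[\tilde V]_4=[V]_4$. Then $\tilde V=a\int\psi^4+O(\hbar)$ is a formal fixed point of \eqref{wilson} with parameter $\tilde\eps$.

Suppose that $(V,\eps)$ and $(\tilde V,\tilde\eps)$ agree below order $\hbar^n$, and let $(P,e)$ be their difference at that order. Then
\[
 P=S_LP+ea\log L\int\psi^4,\qquad[P]_4=0 .
\]
By \eqref{decomp} this forces $e=0$, $[P]_2=0$ and $P^{\rm irr}=0$. Hence $V=\tilde V$ and $\eps=\tilde\eps$.

After the same substitution and a normalization, $\partial_\tau V$ and $\partial_gV$ become eigenvectors $\int\psi^j+O(\hbar)$, with $j=2$ and $j=4$. We normalize all eigenvectors by $[\,\cdot\,]_j=1$. At the first order where two eigenpairs with the same $j$ could differ, their difference $(P,e)$ satisfies
\[
 S_LP=L^{d-jd/4}P+e\int\psi^j,\qquad[P]_j=0 .
\]
Again \eqref{decomp} gives $e=0$ and $P=0$. Thus $\Lambda_2=L^{1/\nu(\eps)}$ and $\Lambda_4=L^{-\omega(\eps)}$ as formal series.
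\end{proof}

\section{proof of Theorem~\ref{mainthm}}
Theorem~\ref{fixthm} gives Gevrey expansions in $\sqrt\eps$. This still allows the coefficient of $\eps^n$ to grow like $(2n)!$. We first improve the bound on the coefficients to $n!$. Bounds of this type go back to \cite{dCR}. We use Polchinski's equation \cite{Polchinski}, as Kopper does in \cite{Kopper}, together with the treatment of local terms in \cite{GMR}.
\begin{prop}\label{gevrey}
The coefficients of $\eps^n$ in $\omega$ and $1/\nu$ are bounded by $C^{n+1}n!$.
\end{prop}
\begin{proof}
We re-expand all series in $x=[V^*]_4=\eps/b_0+\ldots$. Series with coefficients bounded by $C^{n+1}n!$ are stable under composition and inversion \cite{Balser}. So it suffices to bound $\eps$, $\omega$ and $1/\nu$ as series in $x$.

\emph{The flow equation.} Let $V_k$ be the part of degree $2k$ of $V^*$, and let $\sD=l\partial_lS_l|_{l=1}$. Differentiating \eqref{wilson} at $L=1$, with $\hbar=1$, we get
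\begin{equation}\label{flow}
 \sD V_k=-\frac{k\eps}2V_k-F_k,\qquad
 F_k=\frac12\langle u,V_{k+1}''\rangle-\frac12\sum_{i+i'=k+1}\langle u,V_i'\otimes V_{i'}'\rangle .
\end{equation}
Primes on $V$ denote functional derivatives. The bracket contracts two legs with $u$.

We represent a functional $P$ of degree $2k$ as a sum of terms
\[
 \int\dd z\int\dd m(z_1,\ldots,z_{2k})\prod_i\partial^{\alpha_i}\psi^{a_i}(z+z_i),\qquad|\alpha_i|\leq2,
\]
with complex measures $m$. Let $\norm{P}\in[0,\infty]$ be the infimum of $\sum\int\ee^{\diam\{z_i\}}\dd|m|$ over all such representations. Put $w_k=k\norm{V_k}$. Norms and absolute values of series are taken coefficientwise, and $\ll$ is the coefficientwise order. Since $u$ is smooth with compact support,
\[
 \norm{F_k}\ll C\Big(kw_{k+1}+\sum_{i+i'=k+1}w_iw_{i'}\Big).
\]

For $l\geq1$, the map $S_l$ multiplies the norm of a term with $n$ derivatives by at most $l^{d-kd/2-n}$. For $k=1,2$ we replace $z_i$ by $z_1+t(z_i-z_1)$ and apply Taylor's formula in $t$, until every non-local term has at least $3-k$ derivatives. This increases the norm by at most a constant factor, because $\int_0^1D\ee^{tD}\dd t$ and $\int_0^1(1-t)D^2\ee^{tD}\dd t$ are at most $\ee^D$. If $P$ is $O(N)$-invariant, its local quadratic terms with one derivative add up to the integral of a total derivative. So for all $k\geq1$,
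\[
 \norm{S_lP^{\rm irr}}\leq Cl^{-k/6}\norm{P},\qquad|[P]_2|+|[P]_4|\leq C\norm{P}.
\]
In momentum space, the local parts are the values at zero momentum, so $\sD$ respects \eqref{decomp}. For $y_0\geq0$ we have
\[
 P^{\rm irr}=-\int_1^\infty l^{-y_0}S_l(\sD-y_0)P^{\rm irr}\,\frac{\dd l}l .
\]
On $\int\psi^2$ and $\int\psi^4$, the operator $\sD$ has the eigenvalues $d/2$ and $0$. Therefore \eqref{flow} implies
\begin{equation}\label{major}
 w_k\ll C\Big(\delta_{k,2}x+|\eps|w_k+kw_{k+1}+\!\sum_{i+i'=k+1}\!w_iw_{i'}\Big),\qquad x|\eps|\ll C(w_3+w_1w_2).
\end{equation}

\emph{The induction.} For constants $D,H\geq1$ put
\[
 b_{k,n}=\frac{D^nn!}{H^k(k-1)!\,k^2}\quad\text{if }n\geq\max(1,k-1),
\]
and $b_{k,n}=0$ otherwise. We claim that
\begin{equation}\label{conv}
\begin{split}
 kb_{k+1,n}+\sum_{i+i'=k+1}\sum_pb_{i,p}b_{i',n-p}&\leq\frac CH\,b_{k,n},\\
 \sum_{p\geq1}\frac{D^{p+1}(p+1)!}{H^3}\,b_{k,n-p}&\leq\frac{3D}{H^3}\,b_{k,n}.
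\end{split}
\end{equation}
The first line follows from $\binom np\geq\binom{k-1}{i-1}\binom{n-k+1}{p-i+1}$, from $\sum_q\binom mq^{-1}\leq3$, and from $\sum_{i+i'=k+1}(ii')^{-2}\leq Ck^{-2}$. The second follows from $\sum_{p=1}^{n-1}(p+1)!(n-p)!\leq3\,n!$.

We prove
\[
 [x^n]w_k\leq b_{k,n},\qquad[x^{n-1}]|\eps|\leq C_1D^nH^{-3}n!
\]
by induction upwards in $n$ and, for fixed $n$, downwards in $k$. The first bound is trivial for $k>n+1$. For $k\geq3$ we have $w_k=O(x^2)$, so \eqref{major} involves $\eps$ only up to order $n-2$. When we reach $k=2$, the second inequality of \eqref{major} and the first line of \eqref{conv} bound $[x^{n-1}]|\eps|$, with $C_1$ independent of $D$ and $H$. In all cases
\[
 [x^n]w_k\leq C\delta_{k,2}\delta_{n,1}+C\big(H^{-1}+C_1DH^{-3}\big)b_{k,n}.
\]
We put $D=C_2H^2$, so that $b_{2,1}=C_2/4$. The induction closes if $C_2$ and then $H$ are large.

\emph{The eigenvalues.} Let $(j,y,y_0)$ be $(1,1/\nu,d/2)$ or $(2,-\omega,0)$. Let $\dot V$ be the corresponding eigenvector, normalized by $[\dot V]_{2j}=x$, and put $\dot w_k=k\norm{\dot V_k}$. Counting vertices shows that $\dot w_k=O(x^{\max(1,k-j+1)})$. The linearization of \eqref{flow} is
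\[
 (\sD-y_0)\dot V_k=(y-y_0-k\eps/2)\dot V_k-\dot F_k .
\]
As before it gives
\begin{align*}
 \dot w_k&\ll C\Big(\delta_{k,j}x+(|\eps|+|y-y_0|)\dot w_k+k\dot w_{k+1}+\sum_{i+i'=k+1}w_i\dot w_{i'}\Big),\\
 x|y-y_0|&\ll C\Big(x|\eps|+\dot w_{j+1}+\sum_{i+i'=j+1}w_i\dot w_{i'}\Big).
\end{align*}
The same induction proves
\[
 [x^n]\dot w_k\leq H^{j-2}b_{k,n},\qquad[x^{n-1}]|y-y_0|\leq C_3D^nH^{-3}n!,
\]
with $C_3$ independent of $D$ and $H$. Here the bound for $y$ is obtained on reaching $k=j$. For $k>j$ it is not yet needed, since $\dot w_k=O(x^2)$. The source term is covered by $H^{j-2}b_{j,1}=C_2/j^2$. Again it suffices to take $C_2$ and then $H$ large.
\end{proof}

The next lemma is a Tauberian statement in the spirit of Ramis (see \cite{Balser}). It is the reason why we needed a sector of opening greater than $2\pi$ in $\eps$.
\begin{lem}\label{tauber}
Let $\pi<\Theta<3\pi/2$. Let $f(h^2)$ have the Gevrey expansion $\sum f_nh^{2n}$ on $|\arg h|<\Theta/2$, and assume $|f_n|\leq C^{n+1}n!$. Then $\hat f(t)=\sum f_nt^n/n!$ continues to $|\arg t|<\Theta-\pi/2$, with at most exponential growth on closed subsectors. For small $\eps>0$, the value $f(\eps)$ is the Borel sum of $\sum f_n\eps^n$.
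\end{lem}
\begin{proof}
The function $B(w)=\sum f_nw^{2n}/(2n)!$ is even and entire, with $|B(w)|\leq C\ee^{C|w|^2}$. By Theorem~\ref{asymptotics}(c) in the variable $h$, we have the better bound $|B(w)|\leq C\ee^{C|w|}$ in a sector around the positive axis, and $f(h^2)=\int_0^\infty\ee^{-w}B(hw)\,\dd w$. For small $|t|$, termwise integration gives
\[
 \hat f(t)=\frac1{\sqrt\pi}\int_{-\infty}^\infty\ee^{-z^2}B\big(2z\sqrt t\,\big)\,\dd z .
\]
By the better bound, the right-hand side is holomorphic and $O(\ee^{C|t|})$ in a sector around the positive $t$-axis. Fubini's theorem and the identity
\[
 \int_0^\infty\ee^{-s-w^2/4s}\frac{\dd s}{\sqrt{4\pi s}}=\frac12\ee^{-|w|}
\]
now give $f(\eps)=\int_0^\infty\ee^{-s}\hat f(\eps s)\,\dd s$ for small $\eps>0$.

The Laplace transform of $\hat f$ is therefore $f(1/z)/z$. This function is holomorphic and $O(1/|z|)$ for large $|z|$ in closed subsectors of $|\arg z|<\Theta$. We have the inversion formula
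\[
 \hat f(t)=\frac1{2\pi\mathrm i}\int\ee^{tz}f(1/z)\frac{\dd z}z,
\]
where the contour consists of a large circular arc and the rays $\arg z=-\arg t\pm(\pi/2+\delta)$. Rotating the rays continues $\hat f$ to $|\arg t|<\Theta-\pi/2$, with exponential bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm} and Corollary~\ref{sumcor}]
Fix $\vartheta\in(\pi/3,\pi/2)$ and apply Theorem~\ref{fixthm}. The function $\sqrt{\eps/b_0}=h+O(h^2)$ has a Gevrey expansion, and so does its inverse. Hence $\log_L\Lambda_2$ and $-\log_L\Lambda_4$ are functions of $\sqrt\eps$ on the sector $|\arg\sqrt\eps\,|<3\vartheta/2$, with the Gevrey expansions $1/\nu(\eps)$ and $\omega(\eps)$.

Proposition~\ref{gevrey} gives (B1) for these two series. It also allows us to apply Lemma~\ref{tauber} with $\Theta=3\vartheta$. This proves Corollary~\ref{sumcor} and continues the Borel transforms to $|\arg t|<3\vartheta-\pi/2$. The series do not depend on $\vartheta$. Letting $\vartheta\to\pi/2$, we obtain (B2) and (B3).

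By Theorem~\ref{asymptotics}(c), a series satisfies (B1)--(B3) if and only if it is the Gevrey expansion of a function on the sector $|\arg\eps|<3\pi/2$. From $\eps=\beta(g_*)/g_*$ and \eqref{exponents} we get $\omega\,\dd g_*/\dd\eps=g_*$. Therefore
\[
 g_*(\eps)=\frac\eps{\beta_2}\exp\int_0^\eps\Big(\frac1{\omega(s)}-\frac1s\Big)\dd s .
\]
By the stability properties listed after Theorem~\ref{asymptotics}, the series $g_*$ satisfies (B1)--(B3). Since $\beta_2>0$, so does its inverse $\eps(g)$. The same then holds for
\[
 \beta(g)=g\,\eps(g)\quad\text{and}\quad\gamma(g)=\frac{d+\eps(g)}2-\frac1{\nu(\eps(g))}.\qedhere
\]
\end{proof}

\end{document}
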